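\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\title[LCLT for a tagged particle]
{On the local central limit theorem for a tagged particle in asymmetric exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove sharp bounds on the transition probability of a tagged particle, and on its discrete gradient, for a class of lattice gases which need not be reversible. It follows that the central limit theorem for the tagged particle implies its local version, jointly with mixing of the environment. This gives the local central limit theorem for finite range exclusion processes with mean zero jumps (other than nearest neighbor jumps on the line), and for those with a drift in dimension at least three, where we also obtain a renewal theorem.
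\end{abstract}

\section{Introduction}

The motion of a tagged particle in the exclusion process has been studied since the model was introduced \cite{Sp70}. In equilibrium, the central limit theorem (CLT) was proved in \cite{KV86} for symmetric jumps, in \cite{V95} for mean zero jumps, and in \cite{SVY00} for jumps with a drift in dimension $d\ge3$. See \cite{KLO12} and \cite[Section 10.5]{S26} for surveys. Much less is known about the probability of finding the particle at a given site, which is the subject of the local central limit theorem (LCLT). The position of the particle is not a Markov process, and the environment seen from it has no spectral gap, so the usual perturbation argument for characteristic functions is not available.

The closest earlier results we know of are

(i) the upper bound of order $t^{-d/2}$ for the tagged particle in the symmetric exclusion process, obtained in \cite{GGM19} by a method designed for reversible systems;

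(ii) gradient estimates and the LCLT for the averaged transition probability of a random walk among symmetric, time dependent conductances \cite{DD05,DKS23}. There the walk does not influence its environment.

In this paper we extend (i) to non-reversible systems, add a gradient estimate as in (ii), and deduce the LCLT. To our knowledge, none of these three results was previously known for asymmetric exclusion with $d\geq 2$, or with jumps beyond nearest neighbors.

Let us state the outcome for the simple exclusion process. Let $r\ge0$ be a finitely supported function on $\Z^d\setminus\{0\}$. A particle at $x$ jumps to $y$ at rate $r(y-x)$, provided that $y$ is empty. At time zero the tagged particle is at the origin, and the other sites are occupied independently with probability $\rho\in(0,1)$. Let $X_t$ be the position of the tagged particle and $p_t(x)=\Prob(X_t=x)$.

\begin{theorem}
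\label{ThSEP}
Assume that the support of $r$ generates $\Z^d$ and, if $d=1$, that it is not contained in $\{-1,1\}$.

\noindent
(a) There is a constant $C$ such that for all $t\ge1$ and $x,z\in\Z^d$,
\begin{equation}
\label{IntroBounds}
p_t(x)\le Ct^{-d/2},\qquad |p_t(x+z)-p_t(x)|\le C|z|\,t^{-(d+1)/2}.
\end{equation}
(b) Assume in addition that $\sum_z z\,r(z)=0$ or that $d\ge3$, and let $\bar v=(1-\rho)\sum_z z\,r(z)$. Then there is a non-degenerate centered Gaussian density $\fn$ such that
\begin{equation}
\label{IntroLLT}
\lim_{t\to\infty}\ \sup_{x\in\Z^d}\left|t^{d/2}p_t(x)-\fn\left(\frac{x-\bar vt}{\sqrt t}\right)\right|=0 .
\end{equation}
\end{theorem}

By \eqref{IntroLLT}, neither exponent in \eqref{IntroBounds} can be improved. The restriction for $d=1$ cannot be dropped (see Section \ref{SSNN}). For jumps with a drift in dimensions one and two we prove \eqref{IntroBounds}, and we show that the CLT would imply \eqref{IntroLLT}. We do not prove the CLT in those cases.

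We in fact obtain more than \eqref{IntroLLT}. On the event $X_t=x$, the configurations seen from the particle at times $0$ and $t$ are asymptotically independent and in equilibrium. Following \cite{DN20}, we call this joint statement the mixing LCLT (MLCLT). In the presence of a drift it leads to the asymptotics of the expected time spent at a distant site.

The proof starts from the following observation. Given the unlabeled configurations at times $0$ and $t$, the probabilities that the particle starting at $y$ ends at $x$ form a doubly stochastic matrix. We estimate a truncated entropy of this matrix. Its dissipation controls the cost of passing the tag from one particle to another, up to an error. The error is the entropy production \emph{per site} of the unlabeled process, whose integral over all times is at most $\log2$. Only the symmetric part of the dynamics enters these estimates, so the size of the drift plays no role.

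The use of entropy for gradient estimates comes from \cite{BDKY15,DKS23}, and the bound on entropy production per site is familiar from hydrodynamic limits \cite{GPV88}. We also use Nash's differential inequality \cite{N58}, and paths along which a vacancy escorts the tagged particle, as in \cite{Q92,GGM19}.

The paper is organized as follows. Section \ref{ScRes} lists our assumptions and the general results. In Section \ref{ScTag} we work on a large torus, estimate the cost of moving the tag, and derive $L^q$ bounds. Section \ref{ScEnt} contains the entropy estimate and its consequence for the gradient. In Section \ref{ScLLT} we return to $\Z^d$ and prove the general results. Section \ref{ScEx} checks the assumptions in specific models and completes the proof of Theorem \ref{ThSEP}.

\section{Local estimates and mixing}
\label{ScRes}

\subsection{Definitions, assumptions}

\begin{notation}
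\begin{enumerate}
\item $|x|$ is the maximum norm of $x$.
\item For a configuration $\eta\in\{0,1\}^{\Z^d}$ we write $\tau_x\eta=\eta(x+\cdot)$. The configuration $\eta^{xy}$ is obtained by exchanging $\eta(x)$ and $\eta(y)$.
\item $\nu$ is the Bernoulli measure of density $\rho\in(0,1)$, and $\nu^*=\nu(\,\cdot\,|\,\eta(0)=1)$.
\item $\fn_\Sigma$ is the density of the centered normal law with covariance $\Sigma$.
\item $C$ and $c$ are positive constants depending only on $d$, $\rho$ and the jump rates, unless stated otherwise.
\end{enumerate}
\end{notation}

We consider a lattice gas in which a particle jumps from $x$ to $y$ at rate $c(x,y,\eta)\geq 0$. Our assumptions are as follows.

\begin{enumerate}
\item[\bf (H1)] ({\em Finite range}) $c(x,y,\eta)=c(0,y-x,\tau_x\eta)$. For some $R$, this rate vanishes unless $\eta(x)=1$, $\eta(y)=0$ and $|x-y|\le R$, and it depends only on the sites within distance $R$ of $x$.
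\item[\bf (H2)] ({\em Invariance}) On every sufficiently large torus $(\Z/N\Z)^d$, and for every configuration $\eta$,
$$\sum_{x,y}c(x,y,\eta)=\sum_{x,y}c(x,y,\eta^{xy}).$$
\item[\bf (H3)] ({\em Ellipticity}) There is a finite set $S=-S\subset\Z^d\setminus\{0\}$, which generates $\Z^d$ and has more than two elements, such that
$$c(x,y,\eta)+c(y,x,\eta^{xy})>0\quad\text{if } y-x\in S,\ \eta(x)=1,\ \eta(y)=0.$$
\end{enumerate}

Hypothesis {\bf (H2)} says that $\nu$ is invariant on the torus. By {\bf (H1)}, the sum in {\bf (H3)} is bounded below by some $c_0>0$. Note that {\bf (H3)} allows totally asymmetric jumps.

Let $\eta_0$ have law $\nu^*$ and tag the particle at the origin. Let $\xi_t=\tau_{X_t}\eta_t$ be the environment seen from it. For bounded measurable functions $f,g$ put
$$p_t(x;f,g)=\E\big[f(\xi_0)\,g(\xi_t)\,1_{\{X_t=x\}}\big],\qquad p_t(x)=p_t(x;1,1).$$

\begin{definition}
The tagged particle satisfies the MLCLT with velocity $\bar v$ and positive definite covariance $\Sigma$ if, for all bounded measurable $f$ and $g$,
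$$\lim_{t\to\infty}\ \sup_{x\in\Z^d}\left|t^{d/2}p_t(x;f,g)-\nu^*(f)\,\nu^*(g)\,\fn_\Sigma\left(\frac{x-\bar vt}{\sqrt t}\right)\right|=0.$$
\end{definition}

Some of our results need one or both of the following hypotheses.

\begin{enumerate}
\item[\bf (H4)] ({\em CLT}) For some $\bar v\in\R^d$, $(X_t-\bar vt)/\sqrt t$ converges in distribution to a centered normal law with covariance $\Sigma$.
\item[\bf (H5)] ({\em Variance bound}) $\E|X_t-\bar vt|^2\le Ct$ for $t\ge1$.
\end{enumerate}

\subsection{Results}

\begin{theorem}
\label{ThEst}
Assume {\bf (H1)}--{\bf (H3)}. Let $f,g$ be bounded and measurable, with $|f|\le1$. Then for all $t\ge1$ and $x,z\in\Z^d$,
\begin{enumerate}
\item[(A)] $|p_t(x;f,g)|\le Ct^{-d/2}\|g\|_{L^2(\nu^*)}$,
\item[(B)] $|p_t(x+z;f,1)-p_t(x;f,1)|\le C|z|\,t^{-(d+1)/2}$.
\end{enumerate}
Furthermore,
\begin{enumerate}
\item[(C)] $\displaystyle\lim_{t\to\infty}t^{d/2}\sup_x\big|p_t(x;f,g)-\nu^*(f)\nu^*(g)p_t(x)\big|=0$.
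\end{enumerate}
\end{theorem}

\begin{remark}
The constant in (B) does not depend on $f$. So (B) bounds the gradient of $\Prob(X_t=\cdot\,|\,\eta_0)$ in $L^1(\nu^*)$, and not only its average.
\end{remark}

\begin{theorem}
\label{ThLLT}
Assume {\bf (H1)}--{\bf (H4)}. Then $\Sigma$ is positive definite and the tagged particle satisfies the MLCLT.
\end{theorem}

The next statement is an analogue of the renewal theorem for random walks with drift \cite{NS66}.

\begin{theorem}
\label{ThRen}
Assume {\bf (H1)}--{\bf (H5)} and $\bar v\ne0$. Let $x_n\in\Z^d$ satisfy $(x_n-n\bar v)/\sqrt n\to y\in\R^d$. Then for all bounded measurable $f$ and $g$,
$$\lim_{n\to\infty}n^{(d-1)/2}\int_0^\infty p_t(x_n;f,g)\,dt=\nu^*(f)\,\nu^*(g)\int_\R\fn_\Sigma(y-s\bar v)\,ds.$$
\end{theorem}

\section{Moving the tag}
\label{ScTag}

\subsection{Setup}

In this section and the next we assume {\bf (H1)}--{\bf (H3)} and fix $T\ge1$. We work on the torus $\T=(\Z/N\Z)^d$, where $N$ is sufficiently large in terms of $T$. The constants will not depend on $T$ or $N$. We keep the notation $\nu$, $\nu^*$, and $|z|$ now means the distance from $z$ to $0$ in $\T$.

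Let
$$\Omega=\{(x,\eta)\in\T\times\{0,1\}^\T:\ \eta(x)=1\}.$$
We call $x$ the position of the tag. Sums over $(x,\eta)$ or $(y,\zeta)$, or over one entry of such a pair, are always restricted to $\Omega$. A permutation $\pi$ of $\T$ acts on $\Omega$ by $\pi(x,\eta)=(\pi(x),\eta\circ\pi^{-1})$. The transposition of $x$ and $y$ is denoted by $\sigma_{xy}$.

The pair $(X_t,\eta_t)$ is a Markov chain on $\Omega$, which jumps from $\omega=(z,\eta)$ to $\sigma_{xy}\omega$ at rate $c(x,y,\eta)$. Denote its rates by $k(\omega,\omega')$ and its transition probabilities by $P_t(y,\zeta;x,\eta)$. Let $Q_t(\zeta,\eta)$ be the transition probabilities of $\eta_t$ alone.

Each jump into $\eta$ corresponds to exactly one jump into $(x,\eta)$. So by {\bf (H2)} both chains are doubly stochastic. In particular they have no transient states. Together with {\bf (H3)}, this shows that for $t>0$ we have $Q_t(\zeta,\eta)>0$ if and only if $\zeta$ and $\eta$ have the same number of particles. In that case $\nu(\zeta)=\nu(\eta)$.

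Every particle of $\zeta$ ends at one occupied site of $\eta$, and every occupied site of $\eta$ receives one particle of $\zeta$. Hence, for $(y,\zeta),(x,\eta)\in\Omega$,
\begin{equation}
\label{Bistoch}
\sum_{x'}P_t(y,\zeta;x',\eta)=\sum_{y'}P_t(y',\zeta;x,\eta)=Q_t(\zeta,\eta).
\end{equation}
We will also use that, if a function $H$ is invariant under simultaneous translation of its four arguments, then for every $x_0$,
\begin{equation}
\label{Transport}
\sum_{\zeta,x,\eta}H(0,\zeta;x,\eta)=\sum_{y,\zeta,\eta}H(y,\zeta;x_0,\eta).
\end{equation}

Define
$$u_t(x,\eta)=\sum_\zeta P_t(0,\zeta;x,\eta),\qquad v^x_t(y,\zeta)=\sum_\eta P_t(y,\zeta;x,\eta).$$
Thus $\Prob(X_t=x,\eta_t=\eta)=\rho^{-1}\nu(\eta)u_t(x,\eta)$. Let $U$ be either $u_t$ or $v_t^x$. By \eqref{Bistoch} and \eqref{Transport}, for every $\eta$ and every function $G$,
\begin{equation}
\label{Mass}
\sum_zU(z,\eta)\le1,\qquad\sum_{z,\eta'}\nu(\eta')\,U(z,\eta')\,G(\tau_z\eta')=\rho\,\nu^*(G).
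\end{equation}
The second identity shows in particular that $\xi_t$ has law $\nu^*$.

\subsection{Dissipation}

For a convex $C^1$ function $\Psi$ let
$$B_\Psi(s,s')=\Psi(s)-\Psi(s')-\Psi'(s')(s-s').$$

\begin{lemma}
\label{LmDiss}
Let $m_t\ge0$ and $\lambda_t>0$ solve the forward equation of a finite Markov chain with rates $k$, and let $w_t=m_t/\lambda_t$. Then
$$-\frac{d}{dt}\sum_\omega\lambda_t(\omega)\Psi(w_t(\omega))=\sum_{\omega,\omega'}\lambda_t(\omega)\,k(\omega,\omega')\,B_\Psi\big(w_t(\omega),w_t(\omega')\big).$$
\end{lemma}

\begin{proof}
We have $\partial_t(\lambda\Psi(w))=\Psi'(w)\partial_tm+(\Psi(w)-w\Psi'(w))\partial_t\lambda$. Insert the forward equations and write $w,w'$ for the values at $\omega,\omega'$. The transition $\omega\to\omega'$ contributes $\lambda(\omega)k(\omega,\omega')$ times $\Psi(w')+\Psi'(w')(w-w')$ at $\omega'$, and $\lambda(\omega)k(\omega,\omega')$ times $-\Psi(w)$ at $\omega$.
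\end{proof}

We need two elementary inequalities:
\begin{align}
B_\Psi(s,s')&\ge\big(s^{q/2}-s'^{\,q/2}\big)^2&&\text{if }\Psi(s)=s^q,\ q\ge2,\label{BPower}\\
B_\Psi(s,s')&\ge\big(\sqrt s-\sqrt{s'}\big)^2&&\text{if }\Psi(s)=s\log s.\label{BLog}
\end{align}
The first follows from the convexity of $s^{q/2}$. The second follows from $\log(s/s')\ge2(1-\sqrt{s'/s})$.

Let $\cA$ be a finite set of parameters, on which permutations do not act. For $F:\cA\times\Omega\to\R$, $b\in\T$ and $e\in S$ define
$$D_{b,e}(F)=\sum_{\alpha\in\cA}\ \sum_{\substack{\omega=(x,\eta)\\ \eta(x+b)\ne\eta(x+b+e)}}\big(F(\alpha,\sigma_{x+b,x+b+e}\,\omega)-F(\alpha,\omega)\big)^2,$$
and let $D(F)=\max_{b,e}D_{b,e}(F)$. Note that $D_{b,e}$ involves a \emph{single} bond, at a given position relative to the tag. Each pair $(\omega,\omega')$ appearing in $D_{b,e}$ satisfies $k(\omega,\omega')+k(\omega',\omega)\ge c_0$. Therefore
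\begin{equation}
\label{DDir}
D(F)\le\frac{2}{c_0}\sum_\alpha\sum_{\omega,\omega'}k(\omega,\omega')\big(F(\alpha,\omega')-F(\alpha,\omega)\big)^2 .
\end{equation}

\subsection{Paths}

An $S$-path is a sequence of sites whose increments lie in $S$.

\begin{lemma}
\label{LmPath}
Any two sites $x\ne y$ of $\T$ (or of $\Z^d$) are joined by a self-avoiding $S$-path of length at most $C|x-y|$. The path can be chosen to avoid any given third site $z$.
\end{lemma}

\begin{proof}
The first statement holds because $S$ generates $\Z^d$. Suppose that the path contains the piece $z+e,\ z,\ z+e'$. If $e'\ne-e$, replace $z$ by $z+e+e'$. If $e'=-e$, choose $e''\in S\setminus\{e,-e\}$ and replace $z$ by the three sites $z+e+e''$, $z+e''$, $z-e+e''$. Then erase loops.
\end{proof}

The next lemma passes the tag to another particle without changing the configuration. One vacancy suffices.

\begin{lemma}
\label{LmRelabel}
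Let $z,h\in\T\setminus\{0\}$ be distinct. Then
$$\sum_\alpha\ \sum_{\substack{(x,\eta)\\ \eta(x+z)=1,\ \eta(x+h)=0}}\big(F(\alpha,x+z,\eta)-F(\alpha,x,\eta)\big)^2\le C(|z|+|h|)^2D(F).$$
\end{lemma}

\begin{proof}
We describe sites by their position relative to $x$. Call a transposition of two sites differing by an element of $S$ a \emph{step}. For a permutation $\pi$ let $\|\pi\|=\sum_y|\pi(y)-y|$. This quantity is subadditive under composition, and $\|\pi^{-1}\|=\|\pi\|$. We claim that
\begin{itemize}
\item[$(*)$] a permutation $\pi$ which fixes a site $y_0$ is a product of at most $C\|\pi\|$ steps, none of which involves $y_0$.
\end{itemize}
Indeed, a cycle $(y_1\dots y_n)$ is a product of the transpositions $\sigma_{y_iy_{i+1}}$, $i<n$. A transposition $\sigma_{yy'}$ is a product of $2\ell-1$ steps along any self-avoiding $S$-path of length $\ell$ from $y$ to $y'$. So $(*)$ follows from Lemma \ref{LmPath}.

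Let $0=z_0,z_1,\dots,z_m=z$ be a self-avoiding $S$-path with $m\le C|z|$. If $h\ne z_1$, exchange $h$ and $z_1$. Now $z_1$ is empty. Then for $i=1,\dots,m$ do the following.
\begin{enumerate}
\item Exchange $z_{i-1}$ and $z_i$. This step moves the tagged particle to the empty site $z_i$.
\item If $i<m$, exchange $z_{i-1}$ and $z_{i+1}$. This makes $z_{i+1}$ empty.
\end{enumerate}
The resulting permutation $\pi_0$ satisfies $\pi_0(0)=z$ and $\|\pi_0\|\le C(|z|+|h|)$. Finally, apply $\sigma_{0z}\pi_0^{-1}$, which fixes $z$. The total permutation is $\sigma_{0z}$. Since $\eta(x)=\eta(x+z)=1$, it maps $(x,\eta)$ to $(x+z,\eta)$.

Apart from (1), each of these operations fixes the current position of the tag, and we expand it by $(*)$. We get a sequence of $n\le C(|z|+|h|)$ steps which depends only on $z$ and $h$. Let $\omega_j$ be the state after $j$ steps. The tag of $\omega_j$ is at $x+b_j$, where $b_j$ does not depend on $(x,\eta)$. So the map $(x,\eta)\mapsto\omega_j$ is injective.

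For the states in our sum, each step either exchanges an occupied site with an empty one, or leaves the state unchanged. Hence
$$\sum\big(F(\alpha,\omega_{j+1})-F(\alpha,\omega_j)\big)^2\le D(F)$$
for each $j$. The triangle inequality in $\ell^2$ completes the proof.
\end{proof}

For an integer $1\le L<N/2$ let $\Lambda_L=\{z:0<|z|\le L\}$. We call $(x,\eta)$ \emph{$L$-good} if $x+\Lambda_L$ contains at least $\frac\rho2|\Lambda_L|$ occupied sites and at least $\frac{1-\rho}2|\Lambda_L|$ empty sites. Otherwise we call it \emph{$L$-bad}. By \eqref{Mass} and Hoeffding's inequality, for $U=u_t$ or $v_t^x$,
\begin{equation}
\label{Bad}
\sum_{(z,\eta)\ L\text{-bad}}\nu(\eta)U(z,\eta)\le2e^{-cL^d}.
\end{equation}
Put $\kappa=16/\rho$. The following lemma plays the role of the Nash inequality.

\begin{lemma}
\label{LmLevel}
Let $F(\alpha,x,\eta)=\sqrt{\lambda(\alpha,\eta)}\,\gamma(w(\alpha,x,\eta))$, where $\lambda,w\ge0$ and $\sum_xw(\alpha,x,\eta)\le1$ for all $\alpha,\eta$. Assume that $\gamma\geq0$ is increasing and $\gamma(s/4)\le\gamma(s)/2$ for all $s$. Then
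$$\sum_\alpha\ \sum_{(x,\eta)\ L\text{-good}}F^2\,1_{\{w\ge\kappa L^{-d}\}}\le CL^2D(F).$$
\end{lemma}

\begin{proof}
Fix $\alpha$ and an $L$-good state $(x,\eta)$ with $w(x)\ge\kappa L^{-d}$; we suppress $\alpha$ and $\eta$. Since $\sum w\le1$, at most $4L^d/\kappa\le\frac\rho4|\Lambda_L|$ particles $x'$ have $w(x')>w(x)/4$. So there are at least $\frac\rho4|\Lambda_L|$ sites $z\in\Lambda_L$ with $\eta(x+z)=1$ and $F(x+z)\le F(x)/2$. Consequently,
$$F(x)^2\le\frac C{|\Lambda_L|^2}\sum_{\substack{z,h\in\Lambda_L\\ \eta(x+z)=1,\ \eta(x+h)=0}}\big(F(x+z)-F(x)\big)^2.$$
Now sum over $(\alpha,x,\eta)$ and apply Lemma \ref{LmRelabel}.
\end{proof}

\subsection{$L^q$ bounds}

Write $\|U\|_q^q=\sum_{z,\eta}\nu(\eta)|U(z,\eta)|^q$. For symmetric exclusion, bounds of the following type were proved in \cite{GGM19}.

\begin{proposition}
\label{PrLq}
For every $q\ge2$ there is $C_q$ such that for $0<t\le T$ and $x\in\T$,
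$$\|u_t\|_q+\|v_t^x\|_q\le C_q\,t^{-\frac d2(1-\frac1q)}.$$
\end{proposition}

\begin{proof}
Let $U_t$ be $u_t$ or $v_t^x$, and put $Y(t)=\|U_t\|_q^q$, $\beta=d(q-1)$. The function $\nu u_t$ solves the forward equation for the rates $k(\omega,\omega')$. The function $\nu v^x_t$ solves it for the reversed rates $k(\omega',\omega)$. In both cases $\nu$ is a stationary solution. Let $F=\sqrt\nu\,U_t^{q/2}$. Lemma \ref{LmDiss}, \eqref{BPower} and \eqref{DDir} give $D(F)\le-CY'(t)$.

We split the sum defining $Y$ into three parts. The $L$-good states with $U_t\ge\kappa L^{-d}$ contribute at most $CL^2D(F)$, by \eqref{Mass} and Lemma \ref{LmLevel}. The states with $U_t<\kappa L^{-d}$ contribute at most $(\kappa L^{-d})^{q-1}$, by \eqref{Mass}. The $L$-bad states contribute at most $2e^{-cL^d}$, by \eqref{Bad} and $U_t\le1$. Thus, with $C_1$ depending on $q$,
$$Y\le-C_1L^2Y'+C_1L^{-\beta}.$$

Choose $K$ so that $e^{-K/C_1}\le2^{-\beta-1}$. Let $t_0=0$ and $t_{j+1}=t_j+K4^j$. Using $L=2^j$ on $[t_j,t_{j+1}]$ we obtain
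$$Y(t_{j+1})\le C_12^{-j\beta}+2^{-\beta-1}Y(t_j)$$
as long as $t_{j+1}\le T$. Since $Y(0)\le1$, the sequence $2^{j\beta}Y(t_j)$ is bounded by a constant depending on $q$. As $Y$ is non-increasing, the proposition follows.
\end{proof}

\section{From entropy to the gradient}
\label{ScEnt}

\subsection{Setup and results}

For $t>0$ define
$$\lambda_t(\zeta,\eta)=\nu(\zeta)Q_t(\zeta,\eta),\qquad w_t(y,\zeta;x,\eta)=\frac{P_t(y,\zeta;x,\eta)}{Q_t(\zeta,\eta)},$$
with $w_t=0$ when $Q_t=0$. Both marginals of the probability measure $\lambda_t$ equal $\nu$. By \eqref{Bistoch},
\begin{equation}
\label{WSums}
\sum_xw_t\le1,\qquad\sum_yw_t\le1.
\end{equation}
Let
$$a=T^{-d/2},\qquad\gamma(s)=\sqrt{a+s}-\sqrt a=\frac s{\sqrt{a+s}+\sqrt a}.$$
The last expression shows that
\begin{equation}
\label{Gamma}
\gamma(s/4)\le\gamma(s)/2,\qquad\gamma(s)^2\le s,\qquad\gamma(s)^2\ge s/6\ \text{ for }s\ge a.
\end{equation}

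Put $F_t=\sqrt{\lambda_t}\,\gamma(w_t)$. When we write $D(F_t)$, we set $y=0$ and regard $\zeta$ as the parameter $\alpha$. Finally, let
$$J_t=\max_{e\in S}\sum_{\zeta,\eta}\Big(\sqrt{\lambda_t(\zeta,\eta^{0e})}-\sqrt{\lambda_t(\zeta,\eta)}\Big)^2.$$
By \eqref{Transport} with $x_0=-b$ and the second inequality in \eqref{WSums}, for all $b\in\T$ and $e\in S$,
\begin{equation}
\label{WJ}
\sum_{\zeta,x,\eta}w_t(0,\zeta;x,\eta)\Big(\sqrt{\lambda_t(\zeta,\eta^{x+b,x+b+e})}-\sqrt{\lambda_t(\zeta,\eta)}\Big)^2\le J_t.
\end{equation}
In other words, a bond next to the tag costs no more than a bond at a fixed location.

\begin{proposition}
\label{PrFisher}
There is $t\in[T/4,T/2]$ such that $D(F_t)+J_t\le C/T$.
\end{proposition}

Given a function $f$ on $\{0,1\}^\T$ with $|f|\le1$, let
$$\mu(x,\eta)=\E\big[f(\eta_0)\,1_{\{X_T=x,\ \eta_T=\eta\}}\big].$$

\begin{proposition}
\label{PrGrad}
For every $x\in\T$ the following hold.

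\noindent
(A) $\sum_\eta\mu(x,\eta)^2/\nu(\eta)\le CT^{-d}$.

\noindent
(B) Let $e\in S$, and assume that either $b=0$ or $0\notin\{b,b+e\}$. Then
$$\sum_\eta\big|\mu\big(\sigma_{x+b,x+b+e}(x,\eta)\big)-\mu(x,\eta)\big|\le CT^{-(d+1)/2}.$$
\end{proposition}

\subsection{Proof of Proposition \ref{PrFisher}}

We use two functionals. The first is the entropy per site of the unlabeled process,
$$H(t)=-N^{-d}\sum_{\zeta,\eta}\lambda_t(\zeta,\eta)\log Q_t(\zeta,\eta)\in[0,\log2].$$
The second is the truncated entropy of the tag,
$$\Phi(t)=\sum_{\zeta,x,\eta}\lambda_t(\zeta,\eta)\,\Psi\big(w_t(0,\zeta;x,\eta)\big),\qquad\Psi(s)=\int_0^s\log\Big(1+\frac {s'}a\Big)ds'.$$
Both are smooth for $t>0$. Let $I(t)=H'(t)-\Phi'(t)$.

\begin{lemma}
\label{LmI}
$D(F_t)+J_t\le CI(t)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{LmDiss} to the unlabeled chain, with the solutions $Q_t(\zeta,\cdot)$ and $1$ and the function $s\log s$. Multiply by $\nu(\zeta)$ and sum over $\zeta$. By \eqref{BLog} and {\bf (H3)}, for each $e\in S$,
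$$N^dH'(t)\ge c\sum_{b\in\T}\sum_{\zeta,\eta}\Big(\sqrt{\lambda_t(\zeta,\eta^{b,b+e})}-\sqrt{\lambda_t(\zeta,\eta)}\Big)^2.$$
The inner sum does not depend on $b$. Hence
\begin{equation}
\label{JH}
J_t\le CH'(t).
\end{equation}

Next fix $\zeta$ with $\zeta(0)=1$, and restrict to states with the same number of particles as $\zeta$. The function $\nu(\zeta)P_t(0,\zeta;\cdot)$ solves the forward equation on $\Omega$. So does $(x,\eta)\mapsto\lambda_t(\zeta,\eta)$, since by \eqref{Bistoch} it equals $\sum_y\nu(\zeta)P_t(y,\zeta;\cdot)$. The ratio of these two solutions is $w_t$. The function $\Psi(s)$ differs from $(a+s)\log(a+s)$ by an affine function. So Lemma \ref{LmDiss} and \eqref{BLog} give
\begin{equation}
\label{PhiDiss}
-\Phi'(t)\ge\sum_\zeta\sum_{\omega,\omega'}\lambda\,k(\omega,\omega')\big(\gamma(w')-\gamma(w)\big)^2\ge0.
\end{equation}
Here and below, unprimed quantities are evaluated at $\omega$ and primed ones at $\omega'$.

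Consider a pair $(\omega,\omega')$ appearing in $D_{b,e}(F_t)$. If $k(\omega,\omega')\ge c_0/2$, we write
$$F'-F=\sqrt\lambda\,\big(\gamma(w')-\gamma(w)\big)+\gamma(w')\big(\sqrt{\lambda'}-\sqrt\lambda\big).$$
Otherwise $k(\omega',\omega)\ge c_0/2$, and we use the same identity with $\omega$ and $\omega'$ interchanged. In both cases \eqref{Gamma} yields
\begin{align*}
(F'-F)^2\le{}&C\big(\lambda k(\omega,\omega')+\lambda'k(\omega',\omega)\big)\big(\gamma(w')-\gamma(w)\big)^2\\
&+2(w+w')\big(\sqrt{\lambda'}-\sqrt\lambda\big)^2.
\end{align*}
Now sum over $\zeta$ and over the pairs. By \eqref{PhiDiss}, the first line contributes at most $-C\Phi'(t)$. By \eqref{WJ}, the term with $w$ contributes at most $2J_t$. The same holds for the term with $w'$, because $\omega\mapsto\omega'$ is injective and the position of the bond relative to the tag of $\omega'$ depends only on $b$ and $e$. Together with \eqref{JH}, this proves the lemma.
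\end{proof}

\begin{lemma}
\label{LmPhi}
$\Phi(t)\le C+C\sqrt{T\,I(t)}$.
\end{lemma}

\begin{proof}
For $a\le\theta\le1$ let
$$m(\theta)=\sum_{\zeta,x,\eta}\lambda_t\,w_t\,1_{\{w_t>\theta\}},$$
where $y=0$. Note that $\sum_\zeta\lambda_tw_t=\nu u_t$, so $m(\theta)\le1$. Take $L=\lceil(\kappa/\theta)^{1/d}\rceil\le C\sqrt T$. We bound the contribution of the $L$-good states by \eqref{Gamma} and Lemmas \ref{LmLevel} and \ref{LmI}, and that of the $L$-bad states by \eqref{Bad}. This gives
$$m(\theta)\le C\theta^{-2/d}I(t)+2e^{-c/\theta}.$$
Since $m(\theta)\le1$, it follows that $m(\theta)\le C\theta^{-1/d}\sqrt{I(t)}+2e^{-c/\theta}$.

Next,
$$\Psi(s)\le s\log(1+s/a)\le s\big(1+\#\{j\ge0:2^ja<s\}\big).$$
As $w_t\le1$, we conclude that
$$\Phi(t)\le1+\sum_{j\ge0:\ 2^ja<1}m(2^ja)\le C+Ca^{-1/d}\sqrt{I(t)}.$$
It remains to recall that $a^{-1/d}=\sqrt T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PrFisher}]
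Let $Z=\Phi-H+\log2$. Then $Z\ge0$ and $Z'=-I\le0$. By Lemma \ref{LmPhi},
$$Z\le C_2+C_2\sqrt{-TZ'}.$$
So $(1/Z)'\ge1/(4C_2^2T)$ as long as $Z\ge2C_2$. Hence $Z(T/4)\le\max(2C_2,16C_2^2)$, regardless of the values of $Z$ near $t=0$. Therefore
$$\int_{T/4}^{T/2}I(t)\,dt\le Z(T/4)\le C.$$
Thus $I(t)\le C/T$ for some $t\in[T/4,T/2]$, and Lemma \ref{LmI} applies.
\end{proof}

\subsection{Proof of Proposition \ref{PrGrad}}

Let $t$ be given by Proposition \ref{PrFisher}. We drop it from the notation, and write $u=u_{T-t}$ and $M=\lambda w=\nu(\zeta)P_t$. By the Markov property,
\begin{equation}
\label{Markov}
\mu(x,\eta)=\rho^{-1}\sum_{y,\zeta}u^f(y,\zeta)\,M(y,\zeta;x,\eta),
\end{equation}
where $u^f(y,\zeta)=\sum_{\zeta'}f(\zeta')P_{T-t}(0,\zeta';y,\zeta)$ satisfies $|u^f|\le u$. We have $\sum_\eta M=\nu(\zeta)v^x_t(y,\zeta)$. Both $t$ and $T-t$ are at least $T/4$. So H\"older's inequality and Proposition \ref{PrLq} give
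\begin{equation}
\label{Moments}
\sum_{y,\zeta,\eta}u(y,\zeta)^jM(y,\zeta;x,\eta)\le\|u\|_{j+1}^j\|v_t^x\|_{j+1}\le Ca^j,\qquad j=2,4.
\end{equation}

Since $\sum_{y,\zeta}M=\nu(\eta)$, the Cauchy--Schwarz inequality in \eqref{Markov} shows that $\mu(x,\eta)^2\le\rho^{-2}\nu(\eta)\sum_{y,\zeta}u^2M$. Now \eqref{Moments} proves (A).

For (B) we need one more estimate. We claim that for any $x$ and any set $E\subset\{\eta:\eta(x)=1\}$,
\begin{equation}
\label{Weight}
\sum_{y,\zeta}\sum_{\eta\in E}u(y,\zeta)^2\,\lambda(\zeta,\eta)\big(a+w(y,\zeta;x,\eta)\big)\le Ca^2\,\nu(E)^{1/2}.
\end{equation}
Indeed, let $W(\zeta,\eta)=\sum_yu^2(a+w)$. Since $\sum_yu\le1$ and $\sum_yw\le1$,
$$W^2\le2a^2\sum_yu^3+2\sum_yu^4w.$$
By Proposition \ref{PrLq} and \eqref{Moments}, $\sum_{\zeta,\eta}\lambda W^2\le2a^2\|u\|_3^3+Ca^4\le Ca^4$. The second marginal of $\lambda$ is $\nu$, so \eqref{Weight} follows from the Cauchy--Schwarz inequality.

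Now let $\omega=(x,\eta)$ and $\omega'=\sigma_{x+b,x+b+e}\,\omega$. Since $w=\gamma(w)^2+2\sqrt a\,\gamma(w)$, we have $M=F^2+2\sqrt{a\lambda}\,F$. Hence
$$M'-M=(F'-F)\big(F'+F+2\sqrt{a\lambda'}\big)+2\sqrt a\,F\big(\sqrt{\lambda'}-\sqrt\lambda\big).$$
Using $F\le\sqrt{\lambda w}$ and $F'\le\sqrt{\lambda'w'}$, we obtain $|M'-M|\le CAB$, where
$$A^2=(F'-F)^2+w\big(\sqrt{\lambda'}-\sqrt\lambda\big)^2,\qquad B^2=\lambda(a+w)+\lambda'(a+w').$$
The estimate \eqref{Weight} applies to both terms of $B^2$. Indeed, the tag of $\omega'$ does not depend on $\eta$, and the exchange preserves $\nu$. So by \eqref{Markov} and the Cauchy--Schwarz inequality, for any $E$,
\begin{equation}
\label{OnE}
\sum_{\eta\in E}|\mu(\omega')-\mu(\omega)|\le Ca\,\nu(E)^{1/4}\Big(\sum_{y,\zeta}\sum_{\eta\in E}A^2\Big)^{1/2}.
\end{equation}

Let $E_0$ be the set of $\eta$ with $\eta(x)=1$ and $\eta(x+b)\ne\eta(x+b+e)$. By \eqref{Transport} and \eqref{WJ},
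$$\sum_{y,\zeta}\sum_{\eta\in E_0}A^2\le D(F)+J\le C/T.$$
So $E_0$ contributes at most $CaT^{-1/2}$. If $0\notin\{b,b+e\}$, then $\omega'=\omega$ outside $E_0$, and (B) is proved.

It remains to consider $b=0$ and $\eta(x+e)=1$. Then $\omega'=(x+e,\eta)$ and $\lambda'=\lambda$. List the sites of $\T\setminus\{0,e\}$ as $h_1,h_2,\dots$ in order of non-decreasing norm, so that $|h_j|\le Cj$. Let $E_j$ be the set of $\eta$ such that $\eta(x)=\eta(x+e)=1$ and $x+h_j$ is the first empty site in this order. Then $\nu(E_j)\le\rho^j$. By \eqref{Transport} and Lemma \ref{LmRelabel},
$$\sum_{y,\zeta}\sum_{\eta\in E_j}A^2\le Cj^2D(F)\le Cj^2/T.$$
By \eqref{OnE}, these sets contribute at most
$$CaT^{-1/2}\sum_{j\geq1}j\rho^{j/4}\le CT^{-(d+1)/2}.$$
The only configuration left is the one with no empty site. It contributes at most $\rho^{N^d-1}$, which is less than $T^{-(d+1)/2}$ for large $N$. \qed

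\section{From the local estimates to the MLCLT}
\label{ScLLT}

\subsection{Proof of Theorem \ref{ThEst}}

First let $f$ and $g$ be local, that is, depend on finitely many sites. For fixed $t$ and $x$, the quantity $p_t(x;f,g)$ is the limit of its analogue on $\T$ as $N\to\infty$. This is the usual consequence of the graphical construction: the rates are bounded and have finite range, so the relevant event is determined within an almost surely finite box (see e.g.\ \cite{L85}). In particular $\xi_t$ has law $\nu^*$ on $\Z^d$ as well.

On the torus, with $T=t$, we have $p_t(x;f,g)=\sum_\eta\mu(x,\eta)g(\tau_x\eta)$. So (A) follows from Proposition \ref{PrGrad}(A).

The map $\sigma_{x,x+e}$ is a bijection from the states with tag at $x$ to the states with tag at $x+e$. So Proposition \ref{PrGrad}(B) with $b=0$ gives (B) for $z\in S$. Summing along an $S$-path gives (B) for all $z$.

The other case of Proposition \ref{PrGrad}(B) shows that
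\begin{equation}
\label{Exch}
\big|p_t(x;f,g\circ\sigma_{b,b+e})-p_t(x;f,g)\big|\le C\|g\|_\infty\,t^{-(d+1)/2}
\end{equation}
whenever $e\in S$ and $0\notin\{b,b+e\}$.

Since $\xi_0$ and $\xi_t$ have law $\nu^*$, these three estimates extend to bounded measurable $f$ and $g$. To see this, replace $f$ and $g$ by their conditional expectations given the sites of a large box.

We turn to (C), and first show that
\begin{equation}
\label{EndMix}
\lim_{t\to\infty}t^{d/2}\sup_x\big|p_t(x;f,g)-\nu^*(g)\,p_t(x;f,1)\big|=0.
\end{equation}
By (A), we can assume that $g$ is local. Let $g_n$ be the average of $g\circ\pi$ over all permutations $\pi$ of $\{z:0<|z|\le n\}$. By Lemma \ref{LmPath}, each such $\pi$ is a product of transpositions allowed in \eqref{Exch}. So for fixed $n$,
$$\sup_x|p_t(x;f,g_n)-p_t(x;f,g)|=O\big(t^{-(d+1)/2}\big).$$
By (A), the upper limit in \eqref{EndMix} is therefore at most $C\|g_n-\nu^*(g)\|_{L^2(\nu^*)}$. This tends to zero as $n\to\infty$. Indeed, for two independent uniform permutations $\pi$ and $\pi'$, the functions $g\circ\pi$ and $g\circ\pi'$ depend on disjoint sets of sites with probability tending to one. This proves \eqref{EndMix}.

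The reversed rates $\hat c(x,y,\eta)=c(y,x,\eta^{xy})$ also satisfy {\bf (H1)}--{\bf (H3)}. On the torus their transition matrix is the transpose of $P_t$. Hence $p_t(x;f,g)=\hat p_t(-x;g,f)$, first on the torus and then on $\Z^d$. Applying \eqref{EndMix} to the reversed process, we get
$$\lim_{t\to\infty}t^{d/2}\sup_x|p_t(x;f,1)-\nu^*(f)p_t(x)|=0.$$
Together with \eqref{EndMix}, this proves (C). \qed

\subsection{Proof of Theorem \ref{ThLLT}}

In view of Theorem \ref{ThEst}(C), it suffices to prove the following statement, in which the limit law need not be Gaussian.

\begin{proposition}
\label{PrAnyLimit}
Assume {\bf (H1)}--{\bf (H3)}. Let $t_n\to\infty$ and $m_n\in\R^d$ be such that $(X_{t_n}-m_n)/\sqrt{t_n}$ converges in distribution. Then the limit has a bounded Lipschitz density $\varphi$, and
$$\lim_{n\to\infty}\sup_x\left|t_n^{d/2}p_{t_n}(x)-\varphi\left(\frac{x-m_n}{\sqrt{t_n}}\right)\right|=0.$$
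\end{proposition}

\begin{proof}
The functions $\varphi_n(y)=t_n^{d/2}p_{t_n}(\lfloor m_n+y\sqrt{t_n}\rfloor)$ are probability densities on $\R^d$, and the corresponding laws converge to the same limit. By Theorem \ref{ThEst},
$$\varphi_n\le C,\qquad|\varphi_n(y)-\varphi_n(y')|\le C\big(|y-y'|+t_n^{-1/2}\big).$$
Let $\chi_\eps$ be a smooth probability density supported in $\{|y|\le\eps\}$. Its translates are uniformly bounded and uniformly Lipschitz, so $\varphi_n*\chi_\eps$ converges uniformly as $n\to\infty$. On the other hand,
$$\|\varphi_n-\varphi_n*\chi_\eps\|_\infty\le C\big(\eps+t_n^{-1/2}\big).$$
Thus $\varphi_n$ converges uniformly. Its limit is bounded and Lipschitz, and it is the density of the limit law.
\end{proof}

\subsection{Proof of Theorem \ref{ThRen}}

We follow the scheme used for suspension flows in \cite{DN20}. The MLCLT is summed over a window of width $\sqrt n$. The remaining times are handled by a local deviation bound, which is derived from a global one by cutting the trajectory in half.

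\begin{lemma}
\label{LmMD}
({\em Local deviations}) Assume {\bf (H1)}--{\bf (H3)} and {\bf (H5)}. If $t\ge2$ and $\Delta=|x-\bar vt|>0$, then
$$p_t(x)\le Ct^{-d/2}\big(t/\Delta^2\big)^{3/4}.$$
\end{lemma}

\begin{proof}
Let $V=\{y\in\Z^d:|y-\bar vt/2|<\Delta/2\}$. Then $x\notin V+V$, and this remains true in $\T$ for large $N$. On the torus, with $u=u_{t/2}$ and $v=v^x_{t/2}$, we therefore have
$$\rho\,p_t(x)=\sum_{y,\zeta}\nu uv\le\sum_{y,\zeta}\nu uv\,1_{\{y\notin V\}}+\sum_{y,\zeta}\nu uv\,1_{\{x-y\notin V\}}.$$
By H\"older's inequality and Proposition \ref{PrLq}, the first sum on the right is at most
$$\Big(\sum\nu u\,1_{\{y\notin V\}}\Big)^{3/4}\big(\|u\|_5\|v\|_5^4\big)^{1/4}\le Ct^{-d/2}\,\Prob(X_{t/2}\notin V)^{3/4}.$$
The second sum satisfies the same bound, since $\sum\nu v\,1_{\{x-y\notin V\}}=\rho\,\Prob(X_{t/2}\notin V)$ by \eqref{Transport}. Let $N\to\infty$ and use {\bf (H5)} and Chebyshev's inequality.
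\end{proof}

\begin{proof}[Proof of Theorem \ref{ThRen}]
We can assume that $|f|,|g|\le1$. Fix a large $K$ and substitute $t=n+s\sqrt n$. By Theorem \ref{ThLLT},
$$n^{(d-1)/2}\int_{|t-n|\le K\sqrt n}p_t(x_n;f,g)\,dt\to\nu^*(f)\nu^*(g)\int_{-K}^K\fn_\Sigma(y-s\bar v)\,ds.$$
For the other times we use $|p_t(x_n;f,g)|\le p_t(x_n)$.

The number of jumps of the tagged particle up to time $t$ is dominated by a Poisson variable of mean $Ct$, and each jump has length at most $R$. So there is $\eps>0$ such that the times $t\le\eps n$ give an exponentially small contribution.

If $K$ and $n$ are large and $|t-n|>K\sqrt n$, then $|x_n-\bar vt|\ge|\bar v|\,|t-n|/2$. By Lemma \ref{LmMD}, the times $t\in[\eps n,2n]$ outside the window contribute at most
$$Cn^{-d/2+3/4}\int_{K\sqrt n}^\infty s^{-3/2}\,ds\le CK^{-1/2}n^{-(d-1)/2}.$$
The times $t\ge2n$ contribute at most
$$C\int_{2n}^\infty t^{-d/2-3/4}\,dt=o\big(n^{-(d-1)/2}\big).$$
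Letting $n\to\infty$ and then $K\to\infty$ completes the proof.
\end{proof}

\section{Examples}
\label{ScEx}

\subsection{Simple exclusion}

Let $c(x,y,\eta)=r(y-x)\eta(x)(1-\eta(y))$, with $r$ as in Theorem \ref{ThSEP}. Hypothesis {\bf (H1)} is clear. The difference of the two sides of {\bf (H2)} is
$$\sum_{x,y}r(y-x)\big(\eta(x)-\eta(y)\big)=0.$$
Hypothesis {\bf (H3)} holds with $S=\{z:r(z)+r(-z)>0\}$. So Theorem \ref{ThEst} applies, and this proves Theorem \ref{ThSEP}(a).

\subsection{Mean zero jumps}

If $\sum_zz\,r(z)=0$, then {\bf (H4)} holds with $\bar v=0$ in every dimension, by \cite{KV86} for symmetric $r$ and by \cite{V95} in general. Theorem \ref{ThLLT} gives

\begin{corollary}
\label{CrZero}
For simple exclusion as in Theorem \ref{ThSEP} with mean zero jumps, the tagged particle satisfies the MLCLT. In particular,
$$\Prob(X_t=0)\sim(2\pi t)^{-d/2}(\det\Sigma)^{-1/2}.$$
\end{corollary}

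\subsection{Jumps with a drift, $d\ge3$}

Here {\bf (H4)} holds with $\bar v=(1-\rho)\sum_zz\,r(z)$ by \cite{SVY00}; see also \cite[Chapter 6]{KLO12}. The bound {\bf (H5)} is standard, and we recall the argument. We have
$$X_t-\bar vt=\mathcal M_t+\sum_zz\,r(z)\int_0^t\big(\rho-\xi_s(z)\big)\,ds,$$
where $\mathcal M_t$ is a martingale with $\E|\mathcal M_t|^2\le Ct$. Let $\mathcal E$ be the Dirichlet form of the stationary process $\xi_t$. By \cite[Lemma 2.4]{KLO12}, if $|\nu^*(Vg)|^2\le K\mathcal E(g)$ for all local $g$, then $\E\big(\int_0^tV(\xi_s)ds\big)^2\le24Kt$.

We check this condition for $V=\xi(z)-\rho$. Given a local $g$, the function $\phi(b)=\nu^*\big((\xi(b)-\rho)g\big)$ on $\Z^d\setminus\{0\}$ has finite support. It satisfies
$$|\phi(b+e)-\phi(b)|\le\|g\circ\sigma_{b,b+e}-g\|_{L^2(\nu^*)}.$$
The graph on $\Z^d\setminus\{0\}$ with bonds $\{b,b+e\}$, $e\in S$, is connected by Lemma \ref{LmPath}, and it is transient for $d\ge3$. Hence
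$$\phi(z)^2\le C\sum_{b,e}\big(\phi(b+e)-\phi(b)\big)^2\le C\mathcal E(g)$$
for each $z$ in the support of $r$. This proves {\bf (H5)}.

\begin{corollary}
\label{CrDrift}
For simple exclusion as in Theorem \ref{ThSEP} with $d\ge3$ and $\sum_zz\,r(z)\ne0$, the tagged particle satisfies the MLCLT and the conclusion of Theorem \ref{ThRen}.
\end{corollary}

This includes the totally asymmetric process with jumps $e_1,\dots,e_d$. Corollaries \ref{CrZero} and \ref{CrDrift} prove Theorem \ref{ThSEP}(b).

\subsection{Jumps with a drift, $d\le2$}

For $d=2$, and for $d=1$ with jumps beyond nearest neighbors, it is shown in \cite{S06} that the variance of $X_t$ is diffusive in the sense of Laplace transforms. We do not verify {\bf (H4)} in these cases. Nevertheless, all three parts of Theorem \ref{ThEst} hold. By Proposition \ref{PrAnyLimit}, every limit point of the law of $(X_t-\bar vt)/\sqrt t$ has a bounded Lipschitz density, and the convergence to it is local. In particular, the CLT and the MLCLT are equivalent for these models.

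\subsection{Exclusion with speed change}

Let $r$ be as in Theorem \ref{ThSEP} and
$$c(x,y,\eta)=\big(r(y-x)+s_{xy}(\eta)\big)\,\eta(x)(1-\eta(y)).$$
Here $s_{xy}=s_{yx}\ge0$ is translation covariant, has finite range, and does not depend on $\eta(x)$ and $\eta(y)$. The added rates are reversible with respect to $\nu$, and {\bf (H2)} is linear in $c$. So {\bf (H1)}--{\bf (H3)} hold, and Theorem \ref{ThEst} and Proposition \ref{PrAnyLimit} apply.

\subsection{Nearest neighbor jumps on the line}
\label{SSNN}

The only finite symmetric generating set excluded in {\bf (H3)} is $S=\{-1,1\}$ in $\Z$. With such jumps the particles keep their order, and Lemmas \ref{LmPath} and \ref{LmRelabel} fail. Theorem \ref{ThEst} can fail as well. For symmetric nearest neighbor exclusion, $X_t/t^{1/4}$ converges to a normal law \cite{A83}. Hence $\sup_xp_t(x)\ge ct^{-1/4}$ for large $t$, which is incompatible with \eqref{IntroBounds}.

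\end{document}
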